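\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\inpr}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{algorithm}{Algorithm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]

\title{On the Communication Complexity of Splitting: Tight Bounds for the Sum of Two Maximal Monotone Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many bits two parties must exchange to find a zero of the sum of two maximal monotone operators on $\R^n$, when each party knows one operator. If the extended solution set is within distance $R$ of the origin and $n\geq C(R/\epsilon)^{10}$, then $\Theta(nR/\epsilon)$ bits are necessary and sufficient to reach a residual $\epsilon$. The lower bound holds for every randomized protocol, with unlimited local computation and interaction. The upper bound is attained by an anchored version of Spingarn's method with rounded messages. Moreover, $\Omega(R/\epsilon)$ messages are needed unless nearly $n^2$ bits are sent. For two smooth strongly convex functions with condition number $\kappa$, in polynomially large dimension, we obtain the tight bound $\Theta(n\sqrt{\kappa}\log(R/\epsilon))$.
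\end{abstract}

\section{Introduction}
\label{sec:intro}

Convex programs, saddle-point problems and variational inequalities often reduce to finding a zero of $A+B$, where $A$ and $B$ are maximal monotone operators that are easy to handle one at a time. \emph{Splitting methods} exploit this structure. The Douglas--Rachford method \cite{LM}, Spingarn's method of partial inverses \cite{Sp} and the projective splitting methods of Eckstein and Svaiter \cite{ES} all evaluate a resolvent of each operator and then pass a few vectors between the two computations.

The iteration-complexity of these methods is well understood. Pent\'on Machado \cite{PM} proved pointwise $\mathcal{O}(1/\sqrt{k})$ and ergodic $\mathcal{O}(1/k)$ bounds for projective splitting and for Spingarn's method. Anchoring improves the pointwise rate to $\mathcal{O}(1/k)$ \cite{Li,Kim}, and lower bounds of that order are known for fixed-point and proximal oracles \cite{PR,WS}. These lower bounds prescribe how the operators are accessed. They do not exclude a better decomposition method that solves other subproblems, uses second-order information, or transmits sketches in place of vectors.

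What all decomposition methods have in common is that $A$ and $B$ are processed separately. The intrinsic cost of decomposition is therefore the amount of information that must travel between the two sides, that is, the \emph{communication complexity} \cite{Yao} of the problem.

Tsitsiklis and Luo \cite{TL} posed this question in 1987 for the sum of two convex functions on $\R^n$. They proved a lower bound of order $n\log(1/\epsilon)$. Up to logarithmic factors, they gave protocols with $n^2$ bits in general and with $n$ bits when the condition number is fixed. Korhonen and Alistarh \cite{KA} extended the lower bound to many parties. Bounds for linear systems, regression and linear programming in terms of the dimension and the bit length of the data appear in \cite{VWW,GL}.

Lower bounds that grow polynomially with the condition number or with $1/\epsilon$ have been obtained in restricted models. Arjevani and Shamir \cite{AS} showed that $\Omega(\sqrt{\kappa}\log(1/\epsilon))$ rounds are needed if the iterates stay in spans generated by local gradients and Hessians. Without that assumption they treated a single round. The bounds for compressed communication in \cite{HHY} make a span assumption and prescribe the class of compressors. To our knowledge, for unrestricted protocols in high dimension, nothing was known beyond $n$ times a logarithm.

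In this work we close this gap. Let $R$ bound the distance of the origin to the extended solution set, and let $n\geq C(R/\epsilon)^{10}$. We prove that a residual $\epsilon$ costs
\[
\Theta(nR/\epsilon)\ \text{ bits}
\]
(Theorems \ref{thm:upper} and \ref{thm:main}). The lower bound assumes nothing about the form of the messages, their number or the local computations, and it holds already for the normal cones of two affine subspaces. We also prove that $\Omega(R/\epsilon)$ messages are needed unless $\Omega(n^2(\epsilon/R)^4)$ bits are sent. An anchored Spingarn's method with rounded messages attains both bounds. Thus, in this regime, no method or compression scheme improves on classical splitting, suitably anchored and rounded, by more than a constant factor.

For two smooth strongly convex functions we obtain $\Theta(n\sqrt{\kappa}\log(R/\epsilon))$ bits when $n\geq C(\kappa R/\epsilon)^5$ (Theorem \ref{thm:sc}). In high dimension, this determines the dependence on the condition number in the problem of Tsitsiklis and Luo, and it removes the structural assumption from the bound of Arjevani and Shamir for two parties.

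A solution can be written down and verified with $\mathcal{O}(n\log(R/\epsilon))$ bits, so the lower bound cannot come from the size of the answer. Our proof follows the conversation in time. The hard instance is a chain of the classical type \cite{Ne}, whose links alternate between the parties as in \cite{AS}, but here the links are products with two random orthogonal matrices. We condition on one link at a time, as in pointer chasing \cite{NW}, and we track overlaps with hidden vectors, as in lower bounds for matrix--vector queries \cite{SER}. The new ingredient is Lemma \ref{lem:step}. It says that a product with a random orthogonal matrix essentially cannot increase what is publicly known about a vector, and that at most half of the recently acquired knowledge gets through. Its counting step is related in spirit to the density arguments of \cite{GPW}. The upper bounds use the known device of transmitting rounded differences \cite{TL,LKH}.

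Section \ref{sec:prelim} collects the facts we need on monotone operators and random matrices. Section \ref{sec:model} defines the protocols and the stopping criterion. Section \ref{sec:upper} analyzes Spingarn's method with rounded messages, and Section \ref{sec:lower} proves the lower bounds. Section \ref{sec:sc} treats the strongly convex case.

\section{Preliminaries}
\label{sec:prelim}

We write $\norm{\cdot}$ for the Euclidean norm of a vector and the operator norm of a matrix, and $P_W$ for the orthogonal projection onto a subspace $W$. The letter $C$ denotes a sufficiently large absolute constant, and the constants in $\mathcal{O}$, $\Omega$ and $\Theta$ are absolute.

If $A:\R^n\rightrightarrows\R^n$ is maximal monotone, its resolvent $J_A=(I+A)^{-1}$ is single-valued and defined everywhere, and $2J_A-I$ is nonexpansive \cite{BC}. We will use Lieder's bound for the Halpern iteration \cite{Li}.

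\begin{proposition}
\label{prop:halpern}
Let $S$ be a nonexpansive map of a Euclidean space with a fixed point $u^*$. Let $u'_0=0$ and $u'_{k+1}=\frac{k+1}{k+2}S(u'_k)$. Then, for all $k\geq0$,
\[
\norm{u'_k-u^*}\leq\norm{u^*},\qquad \norm{u'_k-S(u'_k)}\leq\frac{2\norm{u^*}}{k+1}.
\]
\end{proposition}

Random orthogonal matrices are always uniformly (Haar) distributed. The following tail bound rests on a known comparison with Gaussian matrices, see \cite{Tr}. We include the proof.

\begin{lemma}
\label{lem:tail}
Let $O$ be a random orthogonal $\nu\times\nu$ matrix. Let $Q$ be a positive semidefinite quadratic form on $\R^{\nu\times\nu}$ whose trace is at most $\tau$ and whose eigenvalues are at most $\lambda$, with respect to the Frobenius inner product. Then, for all $u>0$,
\[
\Prob\left(Q(O)\geq\frac{6\tau}{\nu}+u\right)\leq\exp\left(-\frac{\nu u}{12\lambda}\right).
\]
\end{lemma}

\begin{proof}
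Let $G$ have independent standard Gaussian entries, with polar decomposition $G=O|G|$. Then $O$ is uniform and independent of $|G|$, and $\E|G|=\sigma I$ for some $\sigma>0$. We have $\E\tr|G|^2=\nu^2$ and $\E\tr|G|^4=\nu^2(2\nu+1)\leq3\nu^3$, so H\"older's inequality gives $\sigma^2\geq\nu/3$.

Put $\alpha=1/(4\lambda)$ and let $q_i$ be the eigenvalues of $Q$. Since $\sigma O=\E[G\mid O]$, Jensen's inequality yields
\[
\E e^{\alpha\nu Q(O)/3}\leq\E e^{\alpha Q(G)}=\prod_i(1-2\alpha q_i)^{-1/2}\leq e^{2\alpha\tau}.
\]
The claim follows from Markov's inequality.
\end{proof}

\section{The General Two-Party Framework}
\label{sec:model}

Let $A,B:\R^n\rightrightarrows\R^n$ be maximal monotone. We consider the problem
\begin{equation}
\label{problem}
0\in A(z)+B(z)
\end{equation}
and its \emph{extended solution set} \cite{ES},
\[
S_e(A,B)=\{(z,w):w\in B(z),\ -w\in A(z)\}.
\]
We assume that this set is nonempty and denote by $d_0$ its distance to the origin.

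\subsection{The Protocols}

Alice knows $A$ and Bob knows $B$. They send bits to each other, and the string sent so far is the \emph{transcript}. In a \emph{deterministic protocol}, the transcript determines whether the exchange is over and, if it is not, who speaks next. The next bit is an arbitrary function of the transcript and of the speaker's input. At the end, a party designated in advance outputs a point of $\R^n$, computed from the transcript and from that party's input. A \emph{message} is a maximal run of bits sent by the same party.

A \emph{randomized protocol} is a probability distribution over deterministic ones, so the parties share their coins. Bits and messages are counted in the worst case. Local computation is free. We only assume that all functions are Borel on the finite-dimensional families of inputs used below.

In a deterministic protocol, the pairs of inputs that produce a given partial transcript form a product set \cite{KN}. We will use the following consequence, called the \emph{rectangle property}: independent inputs remain independent conditionally on the transcript.

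\subsection{Stopping Criterion}

\begin{definition}
\emph{A point $z$ is an \emph{$\epsilon$-solution} of \eqref{problem} if there exist $x$, $y$, $b\in B(x)$ and $a\in A(y)$ such that
\[
\max\{\norm{x-z},\norm{y-z},\norm{a+b}\}\leq\epsilon.
\]
A protocol \emph{solves the problem with parameters $(n,R,\epsilon)$} if, whenever $d_0\leq R$, it outputs an $\epsilon$-solution with probability at least $2/3$.}
\end{definition}

This is essentially the pointwise criterion of \cite{PM}: if $\norm{x-y}\leq\epsilon$ and $\norm{a+b}\leq\epsilon$, then both $x$ and $y$ are $\epsilon$-solutions.

\section{Spingarn's Method with Rounded Messages}
\label{sec:upper}

In this section we show that, on average, a bounded number of bits per coordinate and per iteration is enough to retain the optimal rate. For $u=(p,q)\in\R^n\times\R^n$, define
\[
N(u)=\bigl((2J_A-I)(q),\,(2J_B-I)(p)\bigr),\qquad F=I-N.
\]
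The map $N$ is nonexpansive, which is equivalent to
\begin{equation}
\label{eq:coco}
\inpr{F(u)-F(u')}{u-u'}\geq\tfrac12\norm{F(u)-F(u')}^2\qquad\text{for all }u,u'.
\end{equation}
If $(z,w)\in S_e(A,B)$, then $(z+w,z-w)$ is a fixed point of $N$. Hence $N$ has a fixed point $u^*$ with $\norm{u^*}=\sqrt2\,d_0$.

The blocks $F_1$ and $F_2$ of $F$ measure the residual. Indeed, let $x=J_B(p)$, $b=p-x$, $y=J_A(q)$, $a=q-y$ and $z=(p+q)/2$. Then
\begin{equation}
\label{eq:res}
y-z=-\tfrac12F_1(u),\qquad x-z=-\tfrac12F_2(u),\qquad a+b=\tfrac12\bigl(F_1(u)+F_2(u)\bigr).
\end{equation}

In the method below, Alice stores $p_k$ and Bob stores $q_k$. Both know a rounded copy $\hat u_k=(\hat p_k,\hat q_k)$ of $u_k=(p_k,q_k)$.

\begin{algorithm}
\label{alg}
Choose sequences $\delta_k>0$ and $\beta_k\in\left]0,1\right]$, and set $h_k=\delta_k\sqrt{2/n}$ and $u_0=\hat u_{-1}=0$. For $k=0,1,\ldots$
\begin{itemize}
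\item[1.] Alice sends an integer vector $\xi$ nearest to $(p_k-\hat p_{k-1})/h_k$, and both parties set $\hat p_k=\hat p_{k-1}+h_k\xi$. Bob does the same with $q_k$.
\item[2.] Alice computes $F_1(\hat u_k)$ and Bob computes $F_2(\hat u_k)$, each with one resolvent.
\item[3.] Each party updates its own block of
\[
u_{k+1}=\beta_k\bigl(u_k-\tfrac12F(\hat u_k)\bigr).
\]
\end{itemize}
\end{algorithm}

With $\beta_k=1$ and no rounding, this is Spingarn's method in the variables $z=(p+q)/2$ and $w=(p-q)/2$. Step 1 guarantees $\norm{\hat u_k-u_k}\leq\delta_k$. An integer $\xi_i$ has a self-delimiting code of length $\mathcal{O}(1+\log(1+|\xi_i|))$. By concavity of the logarithm, iteration $k$ therefore costs
\begin{equation}
\label{eq:bits}
\mathcal{O}\Bigl(n+n\log\bigl(1+\norm{u_k-\hat u_{k-1}}/\delta_k\bigr)\Bigr)\ \text{ bits}.
\end{equation}

\begin{theorem}
\label{thm:upper}
For all $n$ and all $0<\epsilon\leq R$, a deterministic protocol solves the problem with parameters $(n,R,\epsilon)$ using $\mathcal{O}(nR/\epsilon)$ bits and $\mathcal{O}(R/\epsilon)$ messages.
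\end{theorem}

\begin{proof}
Run Algorithm \ref{alg} with $\beta_k=(k+1)/(k+2)$ and $\delta_k=\delta:=\epsilon/12$. After step 2, each party announces with one bit whether its block of $F(\hat u_k)$ has norm at most $\epsilon$. If both do, they stop, and $(\hat p_k+\hat q_k)/2$ is an $\epsilon$-solution by \eqref{eq:res}.

Let $u'_k$ be the sequence of Proposition \ref{prop:halpern} for $S=I-F/2$. Then $\norm{u'_k}\leq3R$ and $\norm{F(u'_k)}\leq6R/(k+1)$. Put $\Delta_k=u_k-u'_k$ and $g_k=F(\hat u_k)-F(u'_k)$. By \eqref{eq:coco}, $\inpr{g_k}{\Delta_k}\geq\frac12\norm{g_k}^2-\delta\norm{g_k}$. Therefore
\[
\norm{\Delta_{k+1}}^2\leq\norm{\Delta_k-\tfrac12g_k}^2\leq\norm{\Delta_k}^2-\tfrac18\norm{g_k}^2+2\delta^2.
\]
Since $\Delta_0=0$, we obtain
\begin{equation}
\label{eq:energy}
\norm{\Delta_k}^2\leq2k\delta^2,\qquad\sum_{j<k}\norm{g_j}^2\leq16k\delta^2.
\end{equation}
Let $K=\lceil12R/\epsilon\rceil$. By \eqref{eq:energy}, some $k$ with $K\leq k<2K$ has $\norm{g_k}\leq6\delta=\epsilon/2$. For this $k$ we have $\norm{F(\hat u_k)}\leq\epsilon$, so the protocol stops within $2K$ iterations.

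It remains to count the bits. Step 3 and \eqref{eq:energy} give
\[
\norm{u_{k+1}-\hat u_k}\leq\frac{\norm{u_k}}{k+2}+\frac{\norm{F(\hat u_k)}}{2}+\delta\leq\frac{6R}{k+1}+\frac{\norm{g_k}}{2}+2\delta.
\]
As $6R/\delta\leq6K$, the total in \eqref{eq:bits} is at most a constant times
\[
n\sum_{k<2K}\left[1+\log\Bigl(1+\frac{6K}{k+1}\Bigr)+\frac{\norm{g_k}}{\delta}\right].
\]
The logarithms add up to $\log\binom{8K}{2K}=\mathcal{O}(K)$. The last terms add up to at most $8K$, by \eqref{eq:energy} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Lower Bounds for Arbitrary Protocols}
\label{sec:lower}

We first study one product of a matrix held by one party with a vector held by the other. We then iterate the estimate along a chain of such products, and finally encode the chain in an instance of \eqref{problem}.

The vectors of the chain lie in $\R^m$. We fix $\eta\in\left]0,1/4\right]$ and positive integers $\ell$ and $r$ such that
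\begin{equation}
\label{eq:param}
\frac{16\ell^2}{\eta^3}\leq r\leq\frac{\eta m}{48}.
\end{equation}
For a random unit vector $v\in\R^m$ and a $\sigma$-field $\mathcal{G}$, define
\[
\Lambda(v\mid\mathcal{G})=\max_W\,\E\norm{P_Wv}^2,
\]
where $W$ ranges over the $\mathcal{G}$-measurable subspaces of dimension at most $r$. By Ky Fan's principle, this is the expectation of the sum of the $r$ largest eigenvalues of $\E[vv^\top\mid\mathcal{G}]$. It equals $1$ if $\mathcal{G}$ determines $v$, and it equals $r/m$ if $v$ is uniform and independent of $\mathcal{G}$.

\subsection{A Single Matrix--Vector Product}

\begin{lemma}
\label{lem:step}
Let $D\subset\R^m$ be a subspace of dimension at most $r/2$. One party holds a matrix $U$, uniformly distributed among the orthogonal matrices with a prescribed restriction to $D$. The other party holds an input, independent of $U$, that determines a unit vector $v$. Let $\Pi$ be the transcript of a deterministic protocol.
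\begin{itemize}
\item[(a)] If $\Pi$ has at most $\eta rm/400$ bits, then
\[
\Lambda(Uv\mid v,\Pi)\leq\Lambda(v\mid\Pi)+\eta.
\]
\item[(b)] Let $s\leq m/400$ and $1\leq i\leq\ell$ be integers. If $\Pi$ has $is$ bits and $\Pi_0$ consists of the first $(i-1)s$ of them, then
\[
\Lambda(Uv\mid v,\Pi)\leq\tfrac12\Lambda(v\mid\Pi)+\tfrac12\Lambda(v\mid\Pi_0)+\eta.
\]
\end{itemize}
\end{lemma}

\begin{proof}
In case (a), put $\Pi_0=\Pi$. Only transcripts of positive probability are considered. Fix a subspace $W=W(v,\Pi)$ of dimension at most $r$. We have to bound $\E\norm{P_WUv}^2$.

\medskip\noindent\emph{Step 1: removing the directions known at time $\Pi_0$.}
For each value $\pi_0$ of $\Pi_0$, compress the matrix $\E[vv^\top\mid\Pi_0=\pi_0]$ to $D^\perp$. Let $W_0=W_0(\pi_0)$ be spanned by $D$ and the leading $r-1-\dim D$ eigenvectors of this compression. Thus $\dim W_0=r-1$. Put $v'=v-P_{W_0}v$. The compression has trace at most $1$, so
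\begin{equation}
\label{eq:flat}
\norm{\E[v'v'^\top\mid\Pi_0]}\leq\frac{1}{r-\dim D}\leq\frac2r.
\end{equation}
Let $W'$ be the projection of $W$ onto $(UW_0)^\perp$. It has dimension at most $r$, and it depends only on $v$, $\Pi$ and the restriction $U|_{W_0}$. Since $W\subseteq UW_0\oplus W'$,
\[
\norm{P_WUv}^2\leq\norm{P_{W_0}v}^2+\norm{P_{W'}Uv'}^2.
\]
For each value $\pi$ of $\Pi$, let $\mu_\pi$ be the law of $v$ given $\Pi=\pi$, and define
\[
\Sigma_\pi=\int v'v'^\top\,d\mu_\pi(v),\qquad Q_\pi(U)=\int\norm{P_{W'}Uv'}^2\,d\mu_\pi(v)\in[0,1].
\]
Note that $Q_\pi(U)$ is defined for every $U$, whether or not $U$ is compatible with $\pi$. By the rectangle property, $\mu_\Pi$ is also the law of $v$ given $(U,\Pi)$. Hence
\begin{equation}
\label{eq:split}
\E\norm{P_WUv}^2\leq\E\norm{P_{W_0}v}^2+\E Q_\Pi(U).
\end{equation}

Now fix $\pi_0$, give $U$ its original law, and condition on $U|_{W_0}$. The restriction of $U$ to $W_0^\perp$ is then a uniform isometry onto $(UW_0)^\perp$. We identify it with a random orthogonal matrix $O$ of size $\nu=m-r+1\geq m/2$. For every $\pi$ extending $\pi_0$, the function $Q_\pi$ is a positive semidefinite quadratic form in $O$, and
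\begin{equation}
\label{eq:form}
\tr Q_\pi\leq r,\qquad Q_\pi(X)\leq\tr(X\Sigma_\pi X^\top)\quad\text{for all }X.
\end{equation}
We also record two consequences of \eqref{eq:param}:
\begin{equation}
\label{eq:small}
6r/\nu\leq\eta/4,\qquad e^{-m/600}\leq600/m\leq\eta/4.
\end{equation}

\medskip\noindent\emph{Step 2: proof of (a).}
Here $\norm{\Sigma_\pi}\leq2/r$ by \eqref{eq:flat}. Lemma \ref{lem:tail} with $u=\eta/4$ gives
\[
\Prob\bigl(Q_\pi(U)>\eta/2\bigr)\leq e^{-\eta rm/192}\qquad\text{for each }\pi.
\]
There are at most $2^{\eta rm/400}$ transcripts, and $\eta r\geq1$. By the union bound, $Q_\Pi(U)>\eta/2$ has probability at most $e^{-m/600}\leq\eta/4$. Thus $\E Q_\Pi(U)\leq\eta$. Since $\E\norm{P_{W_0}v}^2\leq\Lambda(v\mid\Pi)$, item (a) follows from \eqref{eq:split}.

\medskip\noindent\emph{Step 3: few unrelated continuations can succeed.}
We turn to (b). Say that $\pi$ is \emph{successful} for $U$ if
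\[
Q_\pi(U)>\tfrac12\bigl(\norm{\Sigma_\pi}+\eta\bigr).
\]
Put $\widehat\Sigma_\pi=\Sigma_\pi/(\norm{\Sigma_\pi}+\eta)$, so that $\Vert\widehat\Sigma_\pi\Vert\leq1$ and $\tr\widehat\Sigma_\pi\leq1/\eta$. A sequence $\pi_1,\ldots,\pi_t$ of extensions of the same $\pi_0$, with repetitions allowed, is called \emph{spread} if
\[
\sum_{1\leq j<j'\leq t}\tr\bigl(\widehat\Sigma_{\pi_j}\widehat\Sigma_{\pi_{j'}}\bigr)\leq\frac{t}{2\ell}.
\]
This property does not depend on $U$. Call $U$ \emph{exceptional} if, for some $\pi_0$, there is a spread sequence of length $\ell$ whose members are all successful for $U$. We claim that
\begin{equation}
\label{eq:exc}
\Prob(U\text{ is exceptional})\leq\eta/4.
\end{equation}

Fix $\pi_0$ and a spread sequence of length $\ell$. The matrix $\sum_j\widehat\Sigma_{\pi_j}$ has the same norm as the block matrix with blocks $\widehat\Sigma_{\pi_j}^{1/2}\widehat\Sigma_{\pi_{j'}}^{1/2}$. Its diagonal blocks have norm at most $1$, and its off-diagonal part has Frobenius norm at most $1$. Hence $\Vert\sum_j\widehat\Sigma_{\pi_j}\Vert\leq2$. By \eqref{eq:form}, the quadratic form
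\[
Q=\sum_{j=1}^{\ell}\frac{Q_{\pi_j}}{\norm{\Sigma_{\pi_j}}+\eta}
\]
has trace at most $\ell r/\eta$ and eigenvalues at most $2$.

If all the $\pi_j$ are successful, then $Q>\ell/2$. By \eqref{eq:small} and Lemma \ref{lem:tail} with $u=\ell/4$, this has probability at most $e^{-\ell m/192}$. There are at most $2^{\ell s}$ choices of $\pi_0$, and at most $2^{\ell s}$ sequences for each. As $s\leq m/400$, the union bound gives at most $4^{\ell s}e^{-\ell m/192}\leq e^{-m/600}$, which proves \eqref{eq:exc}.

\medskip\noindent\emph{Step 4: the actual continuation is rarely successful.}
Fix a non-exceptional $U$ and a value $\pi_0$. Among the spread sequences of at most $\ell$ successful extensions of $\pi_0$, choose a longest one, $\pi_1,\ldots,\pi_t$. It may be empty, and $t<\ell$. No successful extension $\pi$ can be appended to it, so every such $\pi$ satisfies
\[
\frac1{2\ell}<\sum_{j\leq t}\tr\bigl(\widehat\Sigma_\pi\widehat\Sigma_{\pi_j}\bigr)\leq\frac1\eta\sum_{j\leq t}\tr\bigl(\Sigma_\pi\widehat\Sigma_{\pi_j}\bigr).
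\]
The chosen sequence depends only on $(U,\pi_0)$. Moreover, two uses of the rectangle property give
\[
\E[\Sigma_\Pi\mid U,\Pi_0]=\E[v'v'^\top\mid U,\Pi_0]=\E[v'v'^\top\mid\Pi_0].
\]
This matrix has norm at most $2/r$ by \eqref{eq:flat}. Markov's inequality and \eqref{eq:param} now show that, for non-exceptional $U$,
\[
\Prob(\Pi\text{ is successful for }U\mid U,\Pi_0)\leq\frac{2\ell}{\eta}\cdot\ell\cdot\frac{2}{r}\cdot\frac1\eta\leq\frac\eta4.
\]
Together with \eqref{eq:exc} and $Q_\Pi\leq1$, this yields $\E Q_\Pi(U)\leq\frac12\E\norm{\Sigma_\Pi}+\eta$. Substituting in \eqref{eq:split},
\[
\E\norm{P_WUv}^2\leq\tfrac12\E\norm{P_{W_0}v}^2+\tfrac12\E\bigl(\norm{P_{W_0}v}^2+\norm{\Sigma_\Pi}\bigr)+\eta.
\]
The first expectation on the right is at most $\Lambda(v\mid\Pi_0)$. The second equals $\E\norm{P_{W_1}v}^2$, where $W_1$ is spanned by $W_0$ and a leading eigenvector of $\Sigma_\Pi$ in $W_0^\perp$. The subspace $W_1$ has dimension $r$ and is determined by $\Pi$, so this expectation is at most $\Lambda(v\mid\Pi)$.
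\end{proof}

It is essential that the two coefficients in (b) add up to exactly one. Because of this, the errors $\eta$ accumulate additively along the chain, and a polynomially large dimension is enough.

\subsection{The Generated Sequence}

Let Alice and Bob hold independent random orthogonal $m\times m$ matrices $U$ and $V$. Put $U_j=U$ for odd $j$ and $U_j=V$ for even $j$. Starting from a fixed unit vector $v_0$, define
\[
v_j=U_jv_{j-1},\qquad\HH_j=\sigma(v_0,\ldots,v_j).
\]
Conditionally on $\HH_j$, the matrices $U$ and $V$ are independent, and each is uniform subject to those relations $U_iv_{i-1}=v_i$, $i\leq j$, that involve it. This follows by induction. Indeed, given $\HH_{j-1}$, revealing $v_j$ reveals the value of one of the matrices on one fixed vector.

\begin{lemma}
\label{lem:orth}
For every $j\geq1$ we have $\E|\inpr{v_0}{v_j}|\leq j\sqrt{2/m}$.
\end{lemma}

\begin{proof}
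We may assume $j\leq m/2$. Let $Y_j=\operatorname{span}(v_0,\ldots,v_{j-1})$ and $\omega_j=\norm{P_{Y_j}v_j}$, with $\omega_0=0$. Let $D$ be the span of the $v_{i-1}$ with $1\leq i<j$ and $i\equiv j\pmod2$. Then $D\subseteq Y_{j-1}$ and $U_jD\subseteq Y_j$.

Given $\HH_{j-1}$, the vector $v_j$ is the sum of $U_jP_Dv_{j-1}$, which has norm at most $\omega_{j-1}$, and a uniform vector on a sphere of radius at most $1$ in $(U_jD)^\perp$. Hence $\E\omega_j^2\leq\E\omega_{j-1}^2+j/(m-j)$. It follows that $\E\inpr{v_0}{v_j}^2\leq\E\omega_j^2\leq2j^2/m$.
\end{proof}

The next lemma limits the speed at which knowledge can move along the chain.

\begin{lemma}
\label{lem:speed}
Let $\Pi$ be the transcript of a deterministic protocol on $(U,V)$, and let $1\leq j\leq r$.
\begin{itemize}
\item[(a)] If the protocol uses at most $\ell\lfloor m/400\rfloor$ bits, then
\[
\Lambda(v_j\mid\HH_{j-1},\Pi)\leq2^\ell(3/4)^{j-1}+j\eta.
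\]
\item[(b)] If it uses at most $\eta rm/400$ bits and fewer than $j$ messages, then
\[
\Lambda(v_j\mid\HH_{j-1},\Pi)\leq j\eta.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $2\leq j\leq r$, condition on $\HH_{j-2}$. Then $U_j$ is uniform with a prescribed restriction to a subspace of dimension at most $r/2$, and $v_{j-1}$ is determined by the other matrix. So Lemma \ref{lem:step} applies to $U_j$ and $v_{j-1}$, and its conclusions can be averaged over $\HH_{j-2}$. For the empty transcript, Lemma \ref{lem:step}(a) and $\Lambda(v_1\mid\HH_0)=r/m\leq\eta$ give
\begin{equation}
\label{eq:start}
\Lambda(v_j\mid\HH_{j-1})\leq j\eta.
\end{equation}

(a) Let $s=\lfloor m/400\rfloor$ and pad the transcript to exactly $\ell s$ bits. Let $\Pi^i$ consist of its first $is$ bits, and put $\Lambda_j(i)=\Lambda(v_j\mid\HH_{j-1},\Pi^i)$. By Lemma \ref{lem:step}(b),
\[
\Lambda_j(i)\leq\tfrac12\Lambda_{j-1}(i)+\tfrac12\Lambda_{j-1}(i-1)+\eta\qquad(j\geq2,\ 1\leq i\leq\ell).
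\]
The bound $\Lambda_j(i)\leq2^i(3/4)^{j-1}+j\eta$ is trivial for $j=1$, and it holds for $i=0$ by \eqref{eq:start}. It follows in general by induction on $j$.

(b) Now let $\Pi^i$ consist of the first $i$ messages, and define $\Lambda_j(i)$ accordingly. Suppose that message $i$ is sent by the party that does not hold $U_j$. By the rectangle property, this message is independent of $v_j$ given $(\HH_{j-1},\Pi^{i-1})$, so $\Lambda_j(i)=\Lambda_j(i-1)$.

For $j\geq2$, the sender of message $i$ does not hold one of $U_j$ and $U_{j-1}$. In either case, Lemma \ref{lem:step}(a) yields $\Lambda_j(i)\leq\Lambda_{j-1}(i-1)+\eta$. If $i<j$, iterating and using \eqref{eq:start} gives $\Lambda_j(i)\leq\Lambda_{j-i}(0)+i\eta\leq j\eta$.
\end{proof}

\subsection{Complexity Results}

Write the points of $\R^{2m}$ as $z=(z',z'')$ and consider the orthogonal map $S(z)=(Vz'',Uz')$. Put $e_j=(v_j,0)$ for even $j$ and $e_j=(0,v_j)$ for odd $j$, so that $Se_j=e_{j+1}$. For an integer $T\geq2$ and $\rho=1-1/T$, let $z_*$ be the solution of the linear system
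\begin{equation}
\label{eq:system}
(I-\rho S)z=\frac{e_0}{\sqrt T},\qquad\text{that is,}\qquad z_*=\frac1{\sqrt T}\sum_{j\geq0}\rho^je_j.
\end{equation}

\begin{theorem}
\label{thm:core}
Let $K\geq T\geq300$ be integers, $M=K+2T$, $\theta=\rho^M$ and $m\geq CM^{10}\theta^{-8}$. Consider a randomized protocol that, for all orthogonal $U$ and $V$ with $\norm{z_*}\leq1$, outputs with probability at least $2/3$ a point $\hat z$ such that $\norm{\hat z-z_*}\leq\theta/8$. Then the following statements hold.
\begin{itemize}
\item[(a)] The protocol uses at least $mK/2000$ bits.
\item[(b)] If it uses at most $K$ messages, then it uses at least $m^2\theta^4/(CM^4)$ bits.
\end{itemize}
\end{theorem}

\begin{proof}
Choose
\[
\eta=\frac{\theta^2}{1200\,TM},\qquad\ell=\lfloor K/4\rfloor,\qquad r=\lfloor\eta m/48\rfloor.
\]
For $C$ large, \eqref{eq:param} holds and $r\geq M$. Suppose that (a) or (b) fails, and draw $U$ and $V$ at random.

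\medskip\noindent\emph{The geometry of the solution.}
Put $c_i=|\inpr{e_0}{e_i}|$. Since $S$ is orthogonal, $|\inpr{e_i}{e_j}|=c_{|i-j|}$. Let
\[
Z=\sum_{i=1}^Mc_i+\sum_{i\geq1}\rho^ic_i.
\]
Lemma \ref{lem:orth} gives $\E Z\leq M^2\sqrt{2/m}$. Hence the event $\mathcal{E}=\{Z\leq\theta/2\}$ has probability at least $11/12$. Note that $\theta\leq e^{-3}$. On $\mathcal{E}$ we have
\begin{equation}
\label{eq:geom}
\norm{z_*}^2\leq\frac{1+2Z}{1+\rho}\leq1,\qquad\inpr{z_*}{e_j}\geq\frac{\rho^j-Z}{\sqrt T}\geq\frac{\theta}{2\sqrt T}\quad(0\leq j\leq M).
\end{equation}
By averaging, we can fix the coins so that the resulting deterministic protocol satisfies
\begin{equation}
\label{eq:success}
\Prob\bigl(\mathcal{E}\text{ holds and }\norm{\hat z-z_*}\leq\theta/8\bigr)\geq\tfrac23\cdot\tfrac{11}{12}>\tfrac12.
\end{equation}

\medskip\noindent\emph{The far part of the chain is unknown.}
We claim that
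\begin{equation}
\label{eq:far}
\Lambda(v_j\mid\HH_{j-1},\Pi)\leq\frac{\theta^2}{600\,T}\qquad(K<j\leq M).
\end{equation}
If (b) fails, then the protocol uses at most $\eta rm/400$ bits when $C$ is large, and \eqref{eq:far} follows from Lemma \ref{lem:speed}(b).

If (a) fails, Lemma \ref{lem:speed}(a) bounds the left side by $0.9^K+M\eta$, because $2^{1/4}\cdot3/4<0.9$. Also $\theta^2\geq\rho^{6K}\geq0.98^K$. Since $K\geq T\geq300$, we get $0.9^K\leq0.92^T\theta^2\leq\theta^2/(1200\,T)$, and \eqref{eq:far} follows again.

\medskip\noindent\emph{The contradiction.}
Suppose that Alice produces the output, so that $\hat z$ is a function of $(U,\Pi)$. Let $\mathcal{J}$ be the set of the $T$ even integers in $\left]K,M\right]$. If Bob produces the output, use the odd integers instead. Put $\zeta=\sum_{j\in\mathcal{J}}e_j$. Let $\tilde z=\hat z/2$ if $\norm{\hat z}\leq2$, and $\tilde z=0$ otherwise.

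For $j\in\mathcal{J}$, the vectors $\tilde z$ and $v_j$ are independent given $(\HH_{j-1},\Pi)$, by the rectangle property. As $\norm{\tilde z}\leq1$, we get $\E\inpr{\tilde z}{e_j}^2\leq\Lambda(v_j\mid\HH_{j-1},\Pi)$. By \eqref{eq:far},
\[
\E|\inpr{\tilde z}{\zeta}|\leq\theta\sqrt{T/600}.
\]
On $\mathcal{E}$ we have $\norm{\zeta}^2\leq T(1+2Z)\leq1.05\,T$, and $\inpr{z_*}{\zeta}\geq\theta\sqrt T/2$ by \eqref{eq:geom}. So the event in \eqref{eq:success} implies $\norm{\hat z}\leq2$ and $\inpr{\hat z}{\zeta}\geq\theta\sqrt T/3$, and therefore $\inpr{\tilde z}{\zeta}\geq\theta\sqrt T/6$. By Markov's inequality, its probability is at most $6/\sqrt{600}<1/4$. This contradicts \eqref{eq:success}.
\end{proof}

We can now prove our main result, which matches both bounds of Theorem \ref{thm:upper}.

\begin{theorem}
\label{thm:main}
Let $R/\epsilon\geq C$ and $n\geq C(R/\epsilon)^{10}$. Consider a randomized protocol that solves the problem with parameters $(n,R,\epsilon)$, even if only when $A$ and $B$ are normal cones of affine subspaces. Then the following statements hold.
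\begin{itemize}
\item[(a)] The protocol uses at least $nR/(C\epsilon)$ bits.
\item[(b)] If it uses at most $R/(C\epsilon)$ messages, then it uses at least $n^2(\epsilon/R)^4/C$ bits.
\end{itemize}
\end{theorem}

\begin{proof}
By scaling we may assume $R=1$. We may also assume $n=2m$, since for odd $n$ we can set the last coordinate equal to zero in both subspaces. Take $K=T=\lfloor1/(336\epsilon)\rfloor$, so that $M=3T$ and $\theta\geq1/21$. Let $A$ and $B$ be the normal cones of
\[
L_A=\{z:z''=\rho Uz'\},\qquad L_B=\{z:z'=\rho Vz''+v_0/\sqrt T\}.
\]
Alice can construct $A$ from $U$, and Bob can construct $B$ from $V$. By \eqref{eq:system}, $L_A\cap L_B=\{z_*\}$. Thus $(z_*,0)\in S_e(A,B)$ and $d_0\leq\norm{z_*}$.

An $\epsilon$-solution $z$ is within distance $\epsilon$ of both subspaces. It therefore violates each of the two defining equations by at most $\sqrt2\,\epsilon$, which gives $\norm{(I-\rho S)(z-z_*)}\leq2\epsilon$. Since $\norm{(I-\rho S)^{-1}}\leq T$, we obtain $\norm{z-z_*}\leq2\epsilon T\leq\theta/8$. Both claims now follow from Theorem \ref{thm:core}.
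\end{proof}

The proof uses only that $x\in L_B$ and $y\in L_A$. Every enlargement of the normal cone of an affine subspace has that subspace as its domain. Hence Theorem \ref{thm:main} also holds for the weaker ergodic criterion of \cite{PM}, in which $a$ and $b$ are only required to lie in enlargements of $A$ and $B$.

\section{The Strongly Convex Case}
\label{sec:sc}

We now turn to the setting of \cite{TL,AS}. Alice knows $f$ and Bob knows $g$. Both functions are $\mu$-strongly convex on $\R^n$ and have $L$-Lipschitz gradients, and $\kappa=L/\mu$. The parties know $\mu$, $L$ and a number $R$ such that the minimizer $z_*$ of $f+g$ satisfies
\begin{equation}
\label{eq:promise}
\norm{z_*}^2+\frac{\norm{\nabla f(z_*)}^2}{\mu L}\leq R^2.
\end{equation}
This is the condition $d_0\leq R$ for the scaled operators $A=\nabla f/\sqrt{\mu L}$ and $B=\nabla g/\sqrt{\mu L}$. The task is to output, with probability at least $2/3$, a point within distance $\epsilon$ of $z_*$.

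\begin{theorem}
\label{thm:sc}
The following statements hold.
\begin{itemize}
\item[(a)] For all $n$, $\kappa$ and $\epsilon\leq R/2$, a deterministic protocol performs the task with $\mathcal{O}(n\sqrt\kappa\log(R/\epsilon))$ bits and $\mathcal{O}(\sqrt\kappa\log(R/\epsilon))$ messages.
\item[(b)] Let $\kappa\geq C$, $R/\epsilon\geq C$ and $n\geq C(\kappa R/\epsilon)^5$. Every randomized protocol that performs the task, even if only for quadratic $f$ and $g$, uses at least $n\sqrt\kappa\log(R/\epsilon)/C$ bits. If it uses at most $\sqrt\kappa\log(R/\epsilon)/C$ messages, then it uses at least $n^2(\epsilon/(\kappa R))^3/C$ bits.
\end{itemize}
\end{theorem}

\begin{proof}
(a) For the scaled operators, $2J_A-I$ and $2J_B-I$ are contractions with factor $\chi=(\sqrt\kappa-1)/(\sqrt\kappa+1)$ \cite[Theorem 1]{GB}. Hence so is $N$. Since $1-\chi^2\geq1/\sqrt\kappa$, we have
\[
\inpr{F(u)}{u-u^*}\geq\tfrac12\norm{F(u)}^2+\frac{\norm{u-u^*}^2}{2\sqrt\kappa}\qquad\text{for all }u.
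\]
Run Algorithm \ref{alg} with $\beta_k=1$. Apply this inequality at $\hat u_k$, and use $\norm{\hat u_k-u^*}^2\geq\frac12\norm{u_k-u^*}^2-\delta_k^2$. As in the proof of Theorem \ref{thm:upper}, we obtain
\begin{equation}
\label{eq:linear}
\norm{u_{k+1}-u^*}^2\leq\Bigl(1-\frac1{4\sqrt\kappa}\Bigr)\norm{u_k-u^*}^2-\tfrac18\norm{F(\hat u_k)}^2+\tfrac52\delta_k^2.
\end{equation}

Divide the run into stages of $K=\lceil12\sqrt\kappa\rceil$ iterations. Suppose that $\norm{u_k-u^*}\leq d$ at the start of a stage, which holds initially with $d=\sqrt2R$. During that stage use $\delta_k=\delta$, where $\delta^2=d^2/(50\sqrt\kappa)$. By \eqref{eq:linear}, the squared distance at the end of the stage is at most $(e^{-3}+1/5)d^2\leq d^2/4$, so the next stage can use $d/2$. Summing \eqref{eq:linear} over the stage also gives
\[
\sum\norm{F(\hat u_k)}^2\leq8d^2+20K\delta^2\leq54K\delta^2.
\]
We have $\norm{u_{k+1}-\hat u_k}\leq\frac12\norm{F(\hat u_k)}+\delta_k$ and $\delta_k\leq2\delta_{k+1}$. By \eqref{eq:bits}, each stage therefore contributes $\mathcal{O}(nK)$ bits. After $\mathcal{O}(\log(R/\epsilon))$ stages, the point $(\hat p_k+\hat q_k)/2$ is within $\epsilon$ of $z_*$.

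(b) By scaling we may assume $L=2$ and $R=2$. We take $n=2m$. For odd $n$, add $z_n^2/2$ to both functions. Put $T=\lfloor\sqrt\kappa/2\rfloor$ and
\begin{align*}
f(z)&=\frac\rho2\norm{z''-Uz'}^2+\frac{\norm z^2}{4T^2},\\
g(z)&=\frac\rho2\norm{z'-Vz''}^2+\frac{\norm z^2}{4T^2}-\frac{\inpr{v_0}{z'-\rho Vz''}}{\sqrt T}.
\end{align*}
The Hessians have their eigenvalues in $[1/(2T^2),2]\subseteq[\mu,L]$. Up to a constant, $f+g$ equals $\frac12\Vert(I-\rho S)z-e_0/\sqrt T\Vert^2$, so its minimizer is the point $z_*$ of \eqref{eq:system}.

If $\norm{z_*}\leq1$, then $\norm{z_*''-Uz_*'}\leq1/T$, and hence $\norm{\nabla f(z_*)}\leq1.5/T$. Since $\mu L\geq1/(T+1)^2$, condition \eqref{eq:promise} holds.

Now take $K=\lfloor(T/2)\ln(1/\epsilon)\rfloor$. For small $\epsilon$ we have $K\geq T$ and
\[
\theta\geq e^{-1.01M/T}\geq\epsilon^{0.51}/8\geq8\epsilon.
\]
Consequently $M^{10}\theta^{-8}=\mathcal{O}((\kappa/\epsilon)^5)$ and $M^4\theta^{-4}=\mathcal{O}((\kappa/\epsilon)^3)$. Theorem \ref{thm:core} gives both claims.
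\end{proof}

\section{Conclusions}

In high dimension, the communication needed to solve a two-operator monotone inclusion is, up to a constant factor, the dimension times the optimal number of splitting iterations. The same is true for the sum of two smooth strongly convex functions. Rounded versions of Spingarn's method attain both bounds, and no protocol saves more than a constant factor in messages unless it sends nearly $n^2$ bits.

Our lower bounds require a polynomially large dimension, and we have not optimized the exponents or the constants. We do not know whether $\Omega(nR/\epsilon)$ already holds for $n$ of order $R/\epsilon$. The case of more than two operators is also not treated here.

\end{document}
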